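\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\bo}{\partial M}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\pb}{\psi_\partial}

\title[Global Lorentzian scattering rigidity]{Global rigidity of analytic metrics from the scattering relation of light rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the scattering relation of light rays determines a real analytic, globally hyperbolic Lorentzian manifold with a spatially compact timelike boundary, up to a conformal diffeomorphism, in the whole region that can exchange signals with the boundary. Trapped rays, conjugate points and non-convex boundaries are allowed. We ask only that this region be connected and that one light ray tangent to the boundary (one of each family, in dimension $1+2$) leave the manifold. For smooth metrics, we recover the boundary jet at concave as well as at convex directions, with no condition on conjugate points. Examples show that neither the tangent ray nor the causality assumption can be dropped.
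\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a Lorentzian manifold of dimension $1+n\ge3$ with a timelike boundary. Its scattering relation $\cS$ lists where, and in which direction, a light ray sent from $\bo$ comes back to $\bo$. It does not change if $g$ is multiplied by a positive function or pulled back by a diffeomorphism fixing $\bo$. The question is whether this is the only ambiguity. Stefanov \cite{S25} showed that $\cS$ determines the jet of $g$, up to those transformations, near a boundary point which is strictly convex in a null direction, and that it determines an analytic $g$ near such a point. He left the global problem for analytic metrics open.

We solve that problem for globally hyperbolic manifolds with a spatially compact boundary. We recover the topology and the conformal class of $D=I^+(\bo)\cap I^-(\bo)$. No larger set can be recovered, since $D$ is itself globally hyperbolic and has the same data as $M$. Points of $D$ need not lie on any ray with both ends on $\bo$. An example is the region $2m<r\le R$ of the Schwarzschild spacetime, with $R>3m$.

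The closest earlier work is that of Yi and Zhang \cite{YZ}. They recover an analytic Lorentzian metric up to an isometry from larger data, which include the timelike geodesics near the light cone. They assume that no null geodesic is trapped, and that each boundary component has a tangent direction satisfying a non-conjugacy condition. They need no causality assumption. We show that with light rays alone, rigidity fails without one, even if no ray is trapped. Stationary metrics were studied in \cite{S24}, and rigidity up to canonical transformations in \cite{ES}.

In the Riemannian case, the jet was recovered at convex points in \cite{LSU}, and at other points under a non-conjugacy condition in \cite{SU}. Vargo \cite{V} proved lens rigidity of non-trapping analytic metrics under such a condition; see \cite{HV} for magnetic systems. Guedes Bonthonneau, Guillarmou and J\'ez\'equel \cite{GGJ} allow a hyperbolic trapped set, and do not need the lengths, but assume a strictly convex boundary and no conjugate points. Our theorem gives analytic lens rigidity with arbitrary trapping and conjugate points.

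We do not settle the interior problem for smooth metrics. We do show that its linearization can have a non-trivial kernel in dimension $1+2$, in contrast with the analytic support theorem for functions in \cite{S17}. We also do not treat boundaries all of whose tangent light rays are trapped, such as the anti-de Sitter boundary studied in \cite{PW}.

\textbf{Brief description of the approach.}
Near a non-degenerate tangency, a light ray meets $\bo$ twice. This defines a boundary involution, as in \cite{Me}. At a convex point it is part of the data. At a concave point it is not, but it is the involution of a fold map, one side of which is given by the data. This determines its Taylor series, and then the jet of the metric.

For analytic metrics, we get a conformal map near the boundary. We continue it along light rays, as isometries are continued along geodesics in \cite{V,YZ}, using the classical projective parameter instead of the length. The data do not tell us that two corresponding rays end at the same parameter, nor that different continuations agree. We prove both by exhausting $D$ by compact causally convex sets. Each new point is joined to the boundary by an incoming and an outgoing ray. If the two form a corner, we can push them into the region already recovered. If they do not, they form a single ray recorded by $\cS$. Trapped rays never enter the argument.

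\section{Main results}

Throughout, $M$ is connected and time oriented, $\bo\ne\emptyset$, and $M$ is a closed subset of a slightly larger Lorentzian manifold $M_e$ without boundary. We call $(M,g)$ analytic if $M_e$, $\bo$ and $g$ are real analytic. A \emph{direction} is a future pointing null vector, up to a positive factor. The directions form a manifold $\Omega$ of dimension $2n$. Those based on $\bo$ form a hypersurface $Y=Y_+\cup G\cup Y_-$, whose parts consist of the inward, tangent and outward directions.

When comparing $(M,g)$ and $(\hat M,\hat g)$, we assume that they have the same boundary (as an analytic manifold, in the analytic case), on which they induce conformal metrics with the same time orientation. A direction in $Y$ is determined by its projection to $T\bo$ and by the side to which it points. This identifies $Y$ with $\hat Y$.

\begin{definition}
A \emph{chord} is a null geodesic segment in $M$ which meets $\bo$ exactly at its two ends. The \emph{scattering relation} $\cS\subset Y\times Y$ is the set of pairs of initial and final directions of the chords which are transversal to $\bo$ at one end at least.
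\end{definition}

This is the relation $\mathcal S^\sharp$ of \cite{S25} with the scaling of the covectors forgotten. Each of the two forms of the data used there determines it.

\begin{definition}
Let $r$ be a defining function of $\bo$, positive inside. For $b\in G$, let $\gamma_b$ be its geodesic in $M_e$, and set $\kappa(b)=-(r\circ\gamma_b)''(0)$, which is defined up to a positive factor. We call $b$ \emph{strictly convex} if $\kappa(b)>0$, \emph{strictly concave} if $\kappa(b)<0$, and \emph{escaping} if $\gamma_b$ reaches $M_e\setminus M$ in the future or in the past.
\end{definition}

Escaping is an open condition, and strictly convex directions are escaping. As in \cite{AFS}, $M$ is \emph{globally hyperbolic} if it has no closed causal curves and the sets $J^+(p)\cap J^-(q)$ are compact. Then $\bo$ is globally hyperbolic too, and we call it \emph{spatially compact} if its Cauchy hypersurfaces are compact. A basic example is $M=\R\times N$, with $N$ compact and the first coordinate a Cauchy temporal function.

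\begin{theorem}[Boundary recovery]\label{thm_jet}
Let $(M,g)$ and $(\hat M,\hat g)$ be smooth and globally hyperbolic, and let $\cS=\hat\cS$. Let $b_*\in G$ be an escaping direction at $x_0$ with $\kappa(b_*)\ne0$. If $n=2$, assume this for both directions in $G$ at $x_0$. Then there are a function $\mu>0$ and a local diffeomorphism $\psi$ fixing $\bo$ such that $g$ and $\mu\psi^*\hat g$ have the same jet on $\bo$ near $x_0$.
\end{theorem}

The proof uses only chords close to the escaping part of $\gamma_{b_*}$. In the strictly convex case it is purely local, and for $n\ge3$ it gives back the theorem of \cite{S25}. For $n=2$, one direction is not enough; see section~\ref{sec_one}.

\begin{theorem}[Global rigidity]\label{thm_main}
Let $(M,g)$ and $(\hat M,\hat g)$ be analytic and globally hyperbolic, with $\bo$ spatially compact. Assume that $D=I^+(\bo)\cap I^-(\bo)\subset M$ is connected, and that
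\begin{itemize}
\item[(E)] $G$ contains an escaping direction; if $n=2$, there is a component of $\bo$ on which each of the two fields of null directions contains one.
\end{itemize}
If $\cS=\hat\cS$, then there are an analytic diffeomorphism $\psi:D\to\hat D$ fixing $\bo$ pointwise, and an analytic $\mu>0$, such that $g=\mu\psi^*\hat g$.
\end{theorem}

\begin{corollary}\label{cor_nt}
Let $(M,g)$ and $(\hat M,\hat g)$ be analytic and globally hyperbolic, with $\bo$ spatially compact. Assume that every null geodesic of $g$ leaves $M$ both in the future and in the past. If $\cS=\hat\cS$, then there is a conformal diffeomorphism $M\to\hat M$ fixing $\bo$.
\end{corollary}

The lens data of a Riemannian manifold consist of the end directions and the lengths of the geodesics which enter it transversally and return to the boundary, each taken up to its first return.

\begin{corollary}\label{cor_riem}
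Let $N$ and $\hat N$ be compact connected analytic Riemannian manifolds of dimension $n\ge2$, with the same boundary, boundary metric and lens data. If one geodesic tangent to $\partial N$ leaves $N$, then there is an isometry $N\to\hat N$ fixing $\partial N$.
\end{corollary}

\begin{theorem}[Counterexamples]\label{thm_ex}\

(a) For every $n\ge2$, Theorem~\ref{thm_main} fails without (E), and Corollary~\ref{cor_riem} fails without the assumption on the tangent geodesic.

(b) There are two analytic manifolds of dimension $1+2$, containing closed timelike curves, which every null geodesic leaves in both directions, and which have the same scattering relation but are not related by a conformal diffeomorphism fixing the boundary.

(c) There are a smooth metric $g$ on a half-space in $\R^{1+2}$, with all directions in $G$ strictly convex, and a smooth symmetric $2$-tensor whose integral over every chord vanishes, but which is not of the form $\mathcal L_Vg+\lambda g$, $V|_{\bo}=0$, in any neighborhood of $0\in\bo$.
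\end{theorem}

\section{Preliminary results}

\subsection{Causality}
Causal curves are future directed, locally Lipschitz, and contained in $M$. We write $\le$ and $\ll$ for the causal and chronological relations. We use the following facts from \cite[Theorem~1.1 and section~2]{AFS}. The relation $\ll$ is open. If $p\ll q\le q'$ or $p\le q\ll q'$, then $p\ll q'$. There is a future pointing timelike vector field tangent to $\bo$. A globally hyperbolic $M$ has a Cauchy temporal function $t$, whose restriction to $\bo$ is a Cauchy temporal function as well. That restriction is proper if $\bo$ is spatially compact.

In a globally hyperbolic $M$, causal curves with ends in a fixed compact set stay in a compact set. Any sequence of them has a subsequence converging uniformly to a causal curve or to a point. Thus $\le$ is closed, and $J^+(K)\cap J^-(K)$ is compact if $K$ is. The directions over a compact set form a compact set, on which the geodesic flow can be parametrized by $t$. Hence limits of null geodesics are null geodesics, with convergence of the directions. Also, a null geodesic staying in a compact subset of $M$ is contained in a compact geodesic segment.

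\begin{lemma}\label{lem_trans}
Let $t$ be a temporal function on $\bo$. Let $\sigma$ be a causal curve from $x\in\bo$ to $z\ne x$, which avoids $\bo$ except at its ends. Then either $\sigma$ is a null geodesic transversal to $\bo$ at $x$, or there are $x'\in\bo$ arbitrarily close to $x$ with $t(x')>t(x)$ and $x'\ll z$. The same holds with time reversed.
\end{lemma}

\begin{proof}
If $x\ll z$, the second alternative holds because $\ll$ is open. Otherwise, no two points of $\sigma$ are chronologically related, so $\sigma$ is a null geodesic, see \cite[Proposition~10.46]{ON}. Suppose that it is tangent to $\bo$ at $x=\sigma(0)$, and extend $t$ smoothly near $x$. Then $r(\sigma(\delta))=O(\delta^2)$ and $t(\sigma(\delta))\ge t(x)+c\delta$ with $c>0$. Follow a fixed past pointing, outward, timelike vector field from $\sigma(\delta)$. We reach a point $x'\in\bo$ in time $O(\delta^2)$. Then $x'\ll z$, and $t(x')>t(x)$ for small $\delta$.
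\end{proof}

\begin{lemma}\label{lem_t}
Let $M$ and $\hat M$ be globally hyperbolic, let $\bo$ be spatially compact, and let $\cS=\hat\cS$. Let $t$ be a Cauchy temporal function of $M$. If $x\neq y$ are in $\bo$, and $x\le y$ in either manifold, then $t(x)<t(y)$.
\end{lemma}

\begin{proof}
Only the statement for $\hat M$ needs a proof. Let $\hat t$ be a Cauchy temporal function of $\hat M$. The closed set $\hat J^+(x)\cap\bo$ lies to the future, within $\bo$, of the compact set $\{\hat t=\hat t(x)\}\cap\bo$. So the proper function $t$ attains its minimum on $\hat J^+(x)\cap\bo$ at some $y$. We must show that $y=x$.

If not, take a causal curve in $\hat M$ from $x$ to $y$. Near $y$, the function $t|_{\bo}$ extends to a temporal function for $\hat g$. By minimality, the curve has no boundary points just before $y$. Let $x'$ be its last boundary point before $y$. By minimality and Lemma~\ref{lem_trans}, the piece from $x'$ to $y$ is a chord transversal at $y$. Then $g$ has a chord from $x'$ to $y$ as well. So $t(x')<t(y)$, a contradiction.
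\end{proof}

\subsection{A conformal normal form}
Let $h_0$ be the metric induced by $g$ on $\bo$. We fix the conformal factor using the conformally invariant $(1+n)$-Laplacian, compare \cite{LS}.

\begin{lemma}\label{lem_nf}
Near $\bo$, a conformal multiple of $g$ can be written as
\begin{equation}\label{nf}
dr^2+h_r,\qquad h_r|_{r=0}=h_0,\qquad \det h_r/\det h_0=1+O(r^\infty),
\end{equation}
where $h_r$ is a family of metrics on $\bo$. The same is true for $\hat g$, with the same $h_0$.

In the analytic case, the normal forms can be taken analytic. Then there is at most one germ at $x\in\bo$ of an analytic conformal map which fixes $\bo$ pointwise and maps $M$ into $\hat M$. It exists if and only if $h_r=\hat h_r$ near $x$.
\end{lemma}

\begin{proof}
Let $r$ be a defining function, positive inside, and put $g_1=|dr|_g^2\,g$. Then $|dr|_{g_1}=1$, so $g_1=dr^2+h_r$ in the coordinates given by the gradient flow of $r$. Moreover, $\partial_r\log|\det h_r|^{1/2}=\Delta_{g_1}r$. So we want to solve
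\[
\operatorname{div}_g\big(|dr|_g^{n-1}\nabla r\big)=0,\qquad r|_{\bo}=0,\qquad |dr|_g^2\,g|_{T\bo}=h_0 .
\]
On $\bo$, the coefficient of $\partial_\nu^2r$ is $n(\partial_\nu r)^{n-1}\ne0$, where $\nu$ is the inner unit normal. Borel's lemma gives a solution up to $O(r^\infty)$. In the analytic case, the Cauchy--Kowalevski theorem gives a unique analytic solution near $\bo$.

The problem is conformally invariant. So a germ as in the statement pulls $\hat r$ back to $r$, and $\hat g_1$ back to $g_1$. It is therefore the identity in the coordinates \eqref{nf}.
\end{proof}

We call this germ the \emph{boundary germ} $\pb$. It acts as the identity on $Y$. If it exists at one point, then it exists on the whole component of $\bo$ containing that point, by analyticity of $h_r-\hat h_r$.

\subsection{Continuation along null geodesics}
Conformal maps are always local diffeomorphisms below. The parameter used in the next proof is classical, see \cite{Ma}.

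\begin{lemma}\label{lem_cont}
Let $g$ and $\hat g$ be analytic, and let $\gamma$ and $\hat\gamma$ be compact null geodesic segments in $M_e$ and $\hat M_e$. Let $f$ be an analytic conformal germ taking the initial direction of $\gamma$ to that of $\hat\gamma$. Then $f$ continues analytically, as a conformal map, along a closed initial segment of $\gamma$, and maps it onto a closed initial segment of $\hat\gamma$. At least one of those two segments is the whole geodesic.
\end{lemma}

\begin{proof}
Along a null geodesic with an affine parameter $s$, consider the equation
\begin{equation}\label{proj}
u''+(n-1)^{-1}\operatorname{Ric}(\dot\gamma,\dot\gamma)\,u=0 .
\end{equation}
If $g$ is replaced by $e^{2\phi}g$, the affine parameter becomes $\int e^{2\phi}ds$, and $(n-1)^{-1}\operatorname{Ric}(\dot\gamma,\dot\gamma)$ changes by $\phi'^2-\phi''$. A direct computation shows that $e^\phi u$ solves the new equation.

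Let $\nu$ range over a small analytic hypersurface in $\Omega$, transversal to the flow at the initial direction $\nu_0$ of $\gamma$. Let $\gamma_\nu$ be the corresponding geodesics, and let $\hat\gamma_\nu$ be the geodesics with initial vectors $df(\dot\gamma_\nu(0))$. Choose solutions $u_1,u_2$ of \eqref{proj} on $\gamma_\nu$, analytic in $\nu$, with a positive Wronskian. Near $s=0$, the map $f$ transforms them into solutions $\hat u_1,\hat u_2$ on $\hat\gamma_\nu$, which extend along that geodesic. The continuous arguments $\theta_\nu=\arg(u_1+iu_2)$ and $\hat\theta_\nu=\arg(\hat u_1+i\hat u_2)$, chosen equal at $0$, have positive derivatives. For small $s$,
\[
f(\gamma_\nu(s))=\hat\gamma_\nu(\hat s),\qquad \hat s=\hat\theta_\nu^{-1}(\theta_\nu(s)).
\]
The function $\hat s(\nu,s)$ is analytic, with $\partial_s\hat s>0$, near $\{\nu_0\}\times[0,s_1]$, where $s_1$ is the first parameter at which one of the two segments ends.

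Let $F$ take the direction of $\gamma_\nu$ at $s$ to that of $\hat\gamma_\nu$ at $\hat s$. It is an analytic local diffeomorphism from $\Omega$ to $\hat\Omega$, defined along the lift of $\gamma|_{[0,s_1]}$. Near $s=0$ it is induced by $f$, so $dF$ maps the tangent spaces of the fibers onto those of the fibers. This persists by analyticity. Hence $F$ covers analytic local diffeomorphisms of the bases. They continue $f$, and are conformal, again by analyticity.
\end{proof}

\section{Recovery of the jet at the boundary}

In this section we prove Theorem~\ref{thm_jet}. Put both metrics in the form \eqref{nf}, and identify the two collars. The Hamiltonian of $g$ is
\[
\tfrac12\rho^2+E(w,r),\qquad w=(x,\xi)\in T^*\bo,\qquad E=\tfrac12h_r^{-1}(\xi,\xi).
\]
Then $\dot r=\rho$ and $\dot\rho=-\partial_rE$. Thus $G=\{\rho=0\}$ in $Y$, and $\kappa=\partial_rE(w,0)$. Let $X$ generate the geodesic flow on $\Omega$. Along $G$ it is tangent to $Y$, and it is tangent to $G$ exactly where $\kappa=0$.

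Let $\kappa(b)\ne0$. For $\omega\in Y$ near $b$, the function $r$ along the geodesic of $\omega$ has a second small zero, at
\begin{equation}\label{T}
T=2\rho/\kappa+O(\rho^2).
\end{equation}
Let $\beta(\omega)\in Y$ be the direction of the geodesic there. Then $\beta$ is a smooth involution which fixes $G$, and $\rho\circ\beta=-\rho+O(\rho^2)$. We call $b$ \emph{determined} if $\hat\kappa(b)\ne0$ and $\hat\beta-\beta=O(\rho^\infty)$ near $b$.

\subsection{Step 1: recovery of the involution}

\begin{proposition}\label{prop_det}
Let $M$ and $\hat M$ be globally hyperbolic, with $\cS=\hat\cS$. If $b_*$ is escaping and $\kappa(b_*)\ne0$, then the determined directions are dense in a neighborhood of $b_*$ in $G$.
\end{proposition}

\begin{proof}
\emph{The convex case.} Let $\kappa(b)>0$. For $\omega\in Y_+$ near $b$, we have $(\omega,\beta(\omega))\in\cS=\hat\cS$. The increment of a temporal function of $\hat g$ along the corresponding $\hat g$-chord tends to $0$ as $\omega\to b$. So that chord is short. Comparing the displacements, we see that its parameter length is $\hat T=T(1+o(1))$. Now $0=\rho\hat T-\frac12\hat\kappa\hat T^2+O(\hat T^3)$ and \eqref{T} give $\hat\kappa(b)=\kappa(b)$. Hence $\hat\beta=\beta$ on $Y_+$ near $b$, and $b$ is determined.

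\emph{The concave case: choice of a ray.} Reversing time if needed, we may assume that $\kappa(b)<0$ and $\gamma_b(-L)\notin M$, with a fixed $L>0$, for all $b$ in a neighborhood of $b_*$. Let $W$ be a small non-empty open subset of that neighborhood.

For almost all $b\in W$, every tangency of $\gamma_b|_{[-L,0]}$ with $\bo$ has $\kappa\ne0$. Indeed, the nearby geodesics form a manifold of dimension $2n-1$, in which $W$ embeds as a hypersurface. Choose a smooth local retraction onto $W$. Send each tangency of a nearby geodesic to that geodesic, and then retract. This is a smooth map between manifolds of dimension $2n-2$. It is critical where $\kappa=0$, because $X$ is tangent to $G$ there. Sard's theorem proves the claim. The set of such $b$ is also open.

Follow such a $\gamma_b$ backward until it leaves $M$. It does so transversally, at a direction $a\in Y_+$. From $a$ to $b$ it has finitely many tangencies $b_1,\dots,b_m=b$, in this order, all strictly concave. Choose $b$ so that $m$ is minimal.

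For $\omega\in Y$ near $b_i$, let $P_i(\omega)\in Y_+$ be the direction near $a$ reached by following the geodesic of $\omega$ backward in $M_e$. Near $b_i$, use $a'\in Y_+$ and the flow parameter as coordinates on $\Omega$. By the Morse lemma with parameters, we can replace the flow parameter by a coordinate $\zeta$ such that
\[
r=\zeta^2-p_i(a'),\qquad dp_i\ne0 .
\]
Thus $Y=\{p_i=\zeta^2\}$, and $\zeta$ is comparable to $\rho$ on $Y$. In suitable coordinates,
\begin{equation}\label{fold}
P_i(u,\zeta)=(u,\zeta^2),\qquad \beta(u,\zeta)=(u,-\zeta).
\end{equation}
Each $p_i$ vanishes on $\{p_m=0\}$ near $a$. Otherwise, for some $b'$ near $b$, the geodesic $\gamma_{b'}$ would miss $\bo$ near $b_i$ or cross it there, and $m$ would decrease. So each $p_i$ is a non-vanishing multiple of $p_m$. Discard the $b_i$ for which the multiple is negative, and renumber the rest.

\emph{The concave case: use of the data.} Let $a'$ be near $a$, with $p_m(a')>0$. Its geodesic misses $\bo$ near the discarded tangencies. Near each remaining $b_i$, it leaves $M$ at some $\omega_i^-\in Y_-$ and comes back at $\omega_i^+=\beta(\omega_i^-)$. With $\omega_0^+=a'$, all pairs $(\omega_{i-1}^+,\omega_i^-)$ belong to $\cS=\hat\cS$.

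Let $a'\to a$. By global hyperbolicity, the corresponding $\hat g$-chords converge to geodesic segments. So the $\hat g$-geodesic from $a$ passes through $b_1,\dots,b_m$. We can therefore define smooth maps $\hat P_i$ near $b_i$ in the same way as $P_i$. With $P_0=\hat P_0=\mathrm{Id}$, we have
\[
P_i(\omega_i^-)=P_{i-1}(\omega_{i-1}^+),\qquad \hat P_i(\omega_i^-)=\hat P_{i-1}(\omega_{i-1}^+).
\]
It follows by induction that $\hat P_i-P_i=O(\rho^\infty)$ near $b_i$. Indeed, $|\rho|$ is comparable to $p_m(a')^{1/2}$ at all $\omega_j^\pm$ with $j\ge1$, and the $\omega_i^-$ fill $Y_-$ near $b_i$. So the estimate for $i-1$ gives the one for $i$ on $Y_-$. By smoothness, it then holds on $Y_+$ too.

In particular, $d\hat P_m=dP_m$ at $b$. The kernels are spanned by $\hat X$ and $X$, so $\hat X$ is transversal to $G$, and $\hat\kappa(b)\ne0$. From $\hat P_m\circ\hat\beta=\hat P_m$ we get $P_m\circ\hat\beta=P_m+O(\rho^\infty)$. Since $\hat\beta$ reverses the sign of $\zeta$, \eqref{fold} gives $\hat\beta=\beta+O(\rho^\infty)$.
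\end{proof}

\subsection{Step 2: the involution determines the jet}

\begin{lemma}\label{lem_q}
Let $b=(x,\xi)$ be determined. Assume that $\hat E-E=r^kq+O(r^{k+1})$ near $x$, where $k\ge1$ and $q$ is a quadratic form on $T^*\bo$. Then $q(b)=0$.
\end{lemma}

\begin{proof}
Start both flows at $(w_\eps,r=0,\rho=\eps)\in Y$, where $w_\eps=b+O(\eps)$. The base point of the image under $\beta$ is $x+T\xi^\sharp+O(\eps^2)$, and $\xi^\sharp\ne0$. So \eqref{T} gives $\hat\kappa(b)=\kappa(b)$. This proves the case $k=1$, in which $\hat\kappa=\kappa+q$.

Let $k\ge2$, and let $\delta w$, $\delta r$ be the differences between the $\hat g$-trajectory and the $g$-trajectory. For $|s|\le C\eps$ we have $r=O(\eps^2)$, and Hamilton's equations give
\begin{align*}
\delta\dot w&=O\big(|\delta w|+|\delta r|+\eps^{2k}\big),\\
\delta\ddot r&=-kq(b)\,r^{k-1}+O\big(|\delta w|+|\delta r|+\eps^{2k-1}\big).
\end{align*}
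Integrating, we find $\delta r=O(\eps^{2k})$ and $\delta w=O(\eps^{2k+1})$. Since $r(s)=\frac12\kappa s(T-s)+O(\eps^3)$,
\[
\delta r(T)=-kq(b)\int_0^T(T-s)\,r(s)^{k-1}ds+O(\eps^{2k+1})=-c\,q(b)\eps^{2k}+O(\eps^{2k+1}),
\]
where $c=k(2/\kappa)^{k+1}\int_0^1(1-u)^ku^{k-1}du\ne0$. Between $T$ and $\hat T$, we have $\hat\rho=-\eps+O(\eps^2)$. Hence $\hat T-T=-c\,q(b)\eps^{2k-1}+O(\eps^{2k})$. The base points of the images under $\hat\beta$ and $\beta$ therefore differ by
\[
-c\,q(b)\,\eps^{2k-1}\xi^\sharp+O(\eps^{2k}).
\]
This is $O(\eps^\infty)$, so $q(b)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_jet}]
Take the neighborhood of $b_*$ given by Proposition~\ref{prop_det}, and let $U\subset\bo$ be its projection. If $n=2$, intersect the projections for the two directions. Suppose that $\hat E-E=r^kq+O(r^{k+1})$ over $U$, as is the case for $k=1$. By Lemma~\ref{lem_q} and continuity, at each point of $U$ the form $q$ vanishes on an open part of the null cone of $h_0$, and on both null lines if $n=2$. Hence $q$ is a multiple of $h_0^{-1}$. The determinant condition in \eqref{nf} says that $q$ is trace free. So $q=0$. By induction, $\hat h_r-h_r=O(r^\infty)$ over $U$.
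\end{proof}

\section{Global rigidity for analytic metrics}

Assume the hypotheses of Theorem~\ref{thm_main}, and let $t$ be as in Lemma~\ref{lem_t}. By a \emph{broken ray} we mean a causal curve made of two null geodesic segments, with a corner in the interior of the manifold. By \cite[Proposition~10.46]{ON}, the corner can be cut by an arbitrarily short timelike segment. In particular, the ends of a broken ray are chronologically related.

\subsection{Step 1: the boundary germ exists on one component}
Let $\Sigma$ be the component of $\bo$ given by (E). The part of $G$ over $\Sigma$ is connected if $n\ge3$. It has two components if $n=2$, since $\Sigma$ is then a cylinder. On each component, $\kappa\not\equiv0$. Otherwise $X$ would be tangent to it, and its geodesics would stay in $\bo$. By analyticity, each component contains an escaping direction with $\kappa\ne0$.

If $\hat h_r\ne h_r$ along $\Sigma$, let $r^kq$ be the first non-zero term of the Taylor series of $\hat E-E$. By Proposition~\ref{prop_det} and Lemma~\ref{lem_q}, $q$ vanishes on an open subset of each of those components, hence on all of them. As above, $q=0$, a contradiction. So $\pb$ exists on $\Sigma$.

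\subsection{Step 2: continuation along a chord}

\begin{lemma}\label{lem_chord}
Let $c$ be a chord from $x$ to $y$, transversal at both ends, and let $\hat c$ be the $\hat g$-chord with the same end directions. Assume that $\pb$ exists at $x$. Then one of the following holds.
\begin{itemize}
\item[(i)] The germ $\pb$ continues along $c$, maps it onto $\hat c$, and arrives at $y$ as the boundary germ.
\item[(ii)] Possibly after exchanging the two manifolds, $c$ is a uniform limit of broken rays in $M$ from $x$ to $y$, and the continuation of $\pb$ along $c$ maps some point of $c$ outside $\hat M$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem_cont}. Exchanging the manifolds if needed, we may assume that $\hat c$ is exhausted. We get a germ $f$ at a point $z\ne x$ of $c$, with $f(z)=y$.

Let $y'\in\bo$ be near $y$. The $\hat g$-geodesics through $y'$ which are close to $\hat c$ are chords. The continuation of $\pb^{-1}$ maps them to the $g$-geodesics with the same initial directions. Those pass through $f^{-1}(y')$, with distinct directions. Since $\cS=\hat\cS$, they are chords ending at $y'$.

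If $z\ne y$, take $y'=y$. Following $c$ up to $z$, and then one of these other chords, we get broken rays converging to $c$. Also, $f$ maps the points of $c$ just after $z$ outside $\hat M$. This is (ii).

If $z=y$, then more than one geodesic passes through both $f^{-1}(y')$ and $y'$ within a convex neighborhood of $y$. So $f^{-1}(y')=y'$. Thus $f$ fixes $\bo$. It maps $M$ into $\hat M$ near $y$, since it maps $c$ to $\hat c$. By Lemma~\ref{lem_nf}, this is (i).
\end{proof}

\subsection{Step 3: the boundary germ exists on all components}
Let $\Gamma\ne\emptyset$ be the union of the components on which $\pb$ exists, and let $\Gamma'=\bo\setminus\Gamma$. We claim that no causal curve in $M$ joins $\Gamma$ and $\Gamma'$.

Otherwise, reversing time if needed, some point of $\Gamma'$ can be reached from $K=\Gamma\cap\{t\ge t_0\}$, for some $t_0$. Among the points of $\Gamma'$ which can be reached from $K$ by a causal curve in $M$ or in $\hat M$, choose $y$ with the least value of $t$. It exists by Lemma~\ref{lem_t}, since $t|_{\bo}$ is proper and $\le$ is closed. Since $\ll$ is open, no point of $K$ is in the chronological past of $y$, in either manifold.

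Take a causal curve from $K$ to $y$, in one of the manifolds. By Lemma~\ref{lem_t} and minimality, its boundary points before $y$ lie in $K$. Let $x$ be the last one. By Lemma~\ref{lem_trans}, applied at both ends, the piece from $x$ to $y$ is a chord transversal at both ends. In Lemma~\ref{lem_chord}, case (ii) would give $x\ll y$ in one of the manifolds. So (i) holds, and $y\in\Gamma$. This contradiction proves the claim.

It follows that $D$ is the disjoint union of the open sets $I^+(\Gamma)\cap I^-(\Gamma)$ and $I^+(\Gamma')\cap I^-(\Gamma')$. As $D$ is connected, $\Gamma'=\emptyset$. From now on, the roles of the two manifolds are symmetric.

\subsection{Step 4: an exhaustion}
For $s\in\R$, set
\[
K_s=\bo\cap\{|t|\le s\},\qquad C_s=J^+(K_s)\cap J^-(K_s),\qquad U_s=\bigcup_{s'<s}C_{s'},
\]
and define $\hat C_s$ and $\hat U_s$ in $\hat M$ with the same $K_s$. The sets $C_s$ are compact, $C_s=\bigcap_{s'>s}C_{s'}$, and $D=\bigcup_sC_s$. By Lemma~\ref{lem_t}, $C_s\cap\bo=K_s$. Since $\ll$ is open, $U_s$ is open in $M$, and
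\begin{equation}\label{inU}
I^+(x)\cap I^-(y)\subset U_s\qquad\text{for }x,y\in K_s .
\end{equation}

For $z\in D$, let $\tau(z)$ be the maximum of $t$ on $J^-(z)\cap\bo$. It is lower semicontinuous because $\ll$ is open, and upper semicontinuous because $\le$ is closed. If $z$ is an interior point, an \emph{incoming generator} of $z$ is a causal curve from some $x\in\bo$ with $t(x)=\tau(z)$ to $z$. By Lemmas~\ref{lem_t} and~\ref{lem_trans}, it is a null geodesic which meets $\bo$ only at $x$, and does so transversally. \emph{Outgoing generators} are defined by reversing time. If $z\in C_s$, its generators lie in $C_s$.

We will prove the following statement for all $s$.
\begin{itemize}
\item[$(A_s)$] There is an analytic conformal diffeomorphism $\psi$ from a neighborhood of $C_s$ in $M_e$ onto a neighborhood of $\hat C_s$ in $\hat M_e$, with $\psi(C_s)=\hat C_s$, whose germ at each point of $K_s$ is $\pb$.
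\end{itemize}
Since generators join each point of $C_s$ to $K_s$ within $C_s$, the germs of $\psi$ on $C_s$ are unique. So the maps for different $s$ agree, and Theorem~\ref{thm_main} will follow. For $s<0$, $(A_s)$ is vacuous. It is thus enough to show that $(A_s)$ implies $(A_{s+\eps})$ for all small $\eps>0$, and that $(A_{s'})$ for all $s'<s$ implies $(A_s)$.

Assume $(A_s)$. Shrink the domain $O$ of $\psi$ so that $\psi(O\cap M)=\psi(O)\cap\hat M$, $\psi=\pb$ near $O\cap\bo$, and $\psi$ preserves the time orientation. For small $\eps$, we have $C_{s+\eps}\subset O$ and $\hat C_{s+\eps}\subset\psi(O)$. Now $C_{s+\eps}$ is the union of $K_{s+\eps}$ and of the causal curves with ends in $K_{s+\eps}$. The map $\psi$ takes those to causal curves in $\hat M$ with the same ends. The same is true for $\psi^{-1}$, and $(A_{s+\eps})$ follows.

\subsection{Step 5: passing to the limit}
Assume $(A_{s'})$ for all $s'<s$. Then we have a conformal diffeomorphism $\psi:U_s\to\hat U_s$, with germ $\pb$ at the boundary points.

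\begin{lemma}\label{lem_loose}
Let $x,y\in K_s$. Let $c:[0,1]\to M$ be a broken ray from $x$ to $y$, or a chord which is a uniform limit of such broken rays. Then $\pb$ continues along $c$, maps it into $\hat C_s$, and arrives at $y$ as $\pb$.
\end{lemma}

\begin{proof}
We first show that $c$ is a uniform limit of paths $c_j$ in $U_s$ with ends on $\bo$. It suffices to do this for a broken ray. Cut its corner by a short timelike segment, and let $z$ be the midpoint of that segment. Up to $z$, the new curve lies in $J^+(x)\cap I^-(y)$. From $z$ on, it lies in $I^+(x)\cap J^-(y)$. Using the flow of a timelike vector field tangent to $\bo$, move the points before $z$ slightly to the future, and those after $z$ slightly to the past, by an amount which is continuous and vanishes at $z$ only. The resulting path lies in $I^+(x)\cap I^-(y)$, hence in $U_s$ by \eqref{inU}.

Suppose that $\pb$ continues along $c|_{[0,u]}$. For large $j$, the same function elements continue it along $c_j|_{[0,u]}$. So they agree with $\psi$ along that path. Therefore the image of $c(u)$ is $\lim\psi(c_j(u))$, which belongs to $\hat C_s$.

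Let $u_1$ be the supremum of such $u$. The image of the last geodesic piece of $c|_{[0,u_1)}$ is a null geodesic in the compact set $\hat C_s$. It is contained in a compact geodesic segment, which we extend slightly in $\hat M_e$. By Lemma~\ref{lem_cont}, the continuation reaches $c(u_1)$. Hence it exists on all of $[0,1]$. The last function element agrees with $\psi$, and thus with $\pb$, near the boundary point $c_j(1)$. So its germ at $y$ is $\pb$.
\end{proof}

Let $z\in C_s$ be an interior point. Take any incoming generator $\sigma$ and any outgoing generator $\sigma'$ of $z$, and let $c$ be their union. Its ends are in $K_s$. If $c$ has a corner at $z$, Lemma~\ref{lem_loose} applies. If not, $c$ is a chord transversal at both ends. Then case (ii) of Lemma~\ref{lem_chord} is excluded by Lemma~\ref{lem_loose}, applied in $M$ or in $\hat M$. So (i) holds, and $\hat c\subset\hat C_s$.

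In both cases, $\pb$ continues forward along $\sigma$ and backward along $\sigma'$ to the same germ $\psi_z$ at $z$, and $\psi_z(z)\in\hat C_s$. Since $\sigma$ and $\sigma'$ were chosen independently, $\psi_z$ depends on neither. For $z\in K_s$, let $\psi_z=\pb$.

We claim that $z\mapsto\psi_z$ is a continuous section over $C_s$ of the sheaf of analytic maps. Let $z_j\to z$ in $C_s$. If the $z_j$ are boundary points, there is nothing to prove. Otherwise, pass to a subsequence along which their incoming generators $\sigma_j$ converge uniformly. Since $\tau$ is continuous, the limit is an incoming generator of $z$ if $z$ is an interior point. If $z\in\bo$, the limit is the point $z$, by Lemma~\ref{lem_t}. In either case, for large $j$, the function elements which continue $\pb$ along the limit also continue it along $\sigma_j$. So $\psi_{z_j}$ is the germ at $z_j$ of a fixed representative of $\psi_z$. This proves the claim.

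A continuous section over a compact set extends to a neighborhood. We thus get an analytic conformal map $\psi$ near $C_s$, with $\psi(C_s)\subset\hat C_s$. By symmetry, we get such a map $\chi$ near $\hat C_s$, with $\chi(\hat C_s)\subset C_s$. The composition $\chi\circ\psi$ is the identity near $K_s$. By continuation along the generators, it is the identity near $C_s$. In the same way, $\psi\circ\chi$ is the identity near $\hat C_s$. This proves $(A_s)$, and Theorem~\ref{thm_main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor_nt}]
Here $D=M$ and (E) holds, so $\hat D$ is conformally diffeomorphic to $M$. A null geodesic through an interior point of $\hat D$ therefore stays in $\hat D$ until it reaches $\bo$, in both directions. Any two interior points of $\hat M$ can be joined in the interior by finitely many null segments, traversed in either sense. Hence $\hat D=\hat M$.
\end{proof}

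\begin{proof}[Proof of Corollary~\ref{cor_riem}]
Let $M=\R\times N$ with the metric $-dt^2+g_N$, and define $\hat M$ in the same way. Then $D=M$, $\hat D=\hat M$ and $\cS=\hat\cS$. The tangent geodesic, traversed in both senses, gives (E). By the uniqueness in Lemma~\ref{lem_nf}, the map $\psi$ of Theorem~\ref{thm_main} commutes with time translations. So it preserves $\partial_t$. This forces $\mu=1$, and then $\psi^*dt=dt$. Thus $\psi$ preserves $t$, and restricts to the required isometry.
\end{proof}

\section{Examples}

\subsection{Proof of Theorem~\ref{thm_ex}(a)}
We use Zoll's classical construction; compare \cite{CK}. On $\R\times\mathbb T^{n-1}\times[-\pi/4,\pi/4]$, let
\[
g_\eps=-dt^2+\cos^2y\,|dx|^2+(1+\eps y)^2dy^2,\qquad |\eps|<1 .
\]
On a null geodesic with $\dot t=1$, the momentum $\eta=\dot x\cos^2y$ is constant, and $(1+\eps y)^2\dot y^2=1-|\eta|^2/\cos^2y$. The tangent rays oscillate forever between the two boundary components. A transversal ray crosses from one to the other. Its increments of $t$ and $x$ are integrals over $[-\pi/4,\pi/4]$ of $1+\eps y$ times even functions of $y$, so they do not depend on $\eps$. Hence neither $\cS$ nor the lens data of the spatial factor depend on $\eps$.

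On the other hand, a conformal diffeomorphism fixing $\bo$ has conformal factor $1$ there. So it preserves the second fundamental form on null vectors. At $y=\pi/4$, that is a non-zero multiple of $(1+\eps\pi/4)^{-1}$, which determines $\eps$. \qed

\subsection{Proof of Theorem~\ref{thm_ex}(b)}
On $\R^3$, take the Heisenberg (Som--Raychaudhuri) metric $g=-(dt+x\,dy)^2+dx^2+dy^2$. Its null geodesics are
\[
x=x_0+\cos s,\qquad y=y_0+\sin s,\qquad t=t_0+\tfrac12s-x_0\sin s-\tfrac14\sin2s .
\]
The isometry $\Psi(t,x,y)=(t+\pi,x,y)$ maps each of them to itself, shifting $s$ by $2\pi$. Put $F=t-2x$, and
\[
M_L=\{0\le F\le L+x^2/4\},\qquad L\ge11 .
\]
Both boundary components are timelike, since $|d(t-\phi(x))|_g^2=\phi'^2+x^2-1$ is positive for $\phi'=2$ and for $\phi'=2+x/2$. The curve $x=2.1\cos s$, $y=2.1\sin s$, $t=5.5-xy/2$ is a closed timelike curve in $M_L$.

Along a null geodesic, $F-s/2$ differs from a constant by at most $B=|x_0|+9/4$. So the geodesic leaves $M_L$ in both directions. Moreover, $L+x^2/4>2|x|+13/2\ge2B$ along it. Therefore all its intersections with the lower boundary precede all those with the upper one.

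Identify $\partial M_L$ with $\partial M_{L+\pi}$ by the identity on the lower component and by $\Psi$ on the upper one. This is an isometry. Chords with both ends on the same component correspond to each other. Each geodesic has one more chord, from its last point on the lower component to its first point on the upper one. It is $\gamma|_{[s_0,s_1]}$ in $M_L$ and $\gamma|_{[s_0,s_1+2\pi]}$ in $M_{L+\pi}$, and these have corresponding end directions. So the scattering relations agree.

All null geodesics from a point $p$ pass through $\Psi(p)$. Hence the points $\gamma(s_0+2\pi k)$, $k\ge1$, are conjugate to $\gamma(s_0)$, and the longer chord has more conjugate points. A conformal diffeomorphism fixing the boundary would preserve their number. \qed

\subsection{Proof of Theorem~\ref{thm_ex}(c)}
By Cohen's example \cite[section~8.9]{H}, there are smooth complex functions $\alpha(t,x)$ and $R(t,x)$, vanishing for $x\le0$, such that
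\[
R_x+\alpha R_t=0,\qquad 0\in\operatorname{supp}R .
\]
Then $a=R_t$ does not vanish identically near $0$, and $a_x+\alpha a_t+\alpha_ta=0$. Let $(\tau,\xi,\eta)$ be dual to $(t,x,y)$. On $\{x\ge0\}$, take the metric whose dual is
\[
H=|Z|^2-e^{-2x}\tau^2,\qquad Z=\xi+i\eta+\alpha\tau .
\]
On the boundary, $\partial_xH=2\tau^2$, so all directions in $G$ are strictly convex. Let $\mathcal Z=\partial_x+i\partial_y+\alpha\partial_t$, and normalize the Poisson bracket by $\{\xi,x\}=1$. Then $\{H,\tau\}=-(\alpha_t\bar Z+\bar\alpha_tZ)\tau$, and $\{H,\bar Z\}$ is divisible by $\tau$. Therefore, up to a quadratic form with smooth coefficients,
\[
\Big\{H,\frac{a\bar Z^2}{\tau}\Big\}\equiv\frac{\bar Z^3}{\tau}\,(\mathcal Za+\alpha_ta)+\frac{\bar Z^2Z}{\tau}\,(\bar{\mathcal Z}a+\bar\alpha_ta).
\]
The first term is zero. On the null cone, $\bar Z^2Z/\tau=e^{-2x}\tau\bar Z$. So $u=\operatorname{Re}(a\bar Z^2/\tau)$, which is smooth on the null cone, satisfies $\{H,u\}=q$ there, with $q$ a smooth real quadratic form. Since $u=0$ on the boundary, $q$ integrates to zero over every chord.

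Suppose that near $0$, the tensor corresponding to $q$ has the excluded form. Then $q=\{H,v\}$ on the null cone, where $v$ is linear in the covector and vanishes on the boundary. Every null geodesic passing close to $0$ meets the boundary nearby, so $u=v$ on the null cone near $0$. On the circle $\tau=1$, $Z=e^{-x+i\theta}$, we have $u=e^{-2x}\operatorname{Re}(ae^{-2i\theta})$, while $v$ has degree at most one in $e^{\pm i\theta}$. So $a=0$ near $0$, a contradiction. \qed

\subsection{One direction does not suffice when $n=2$}\label{sec_one}
The argument in \cite{S25} varies the null direction within $T_x\bo$, which is possible only for $n\ge3$. For $n=2$, consider near $r=0$ the dual metrics
\[
w_k(r)^{-2}\rho^2+\big(\eta-(1-r)\tau\big)\big(\eta+(1+kr)\tau\big),\qquad k=0,1,\quad w_k(0)=1 .
\]
The direction $\eta=\tau$ is strictly convex for both. Near it, put $d=1-\eta/\tau$. The displacement along a chord is the gradient in $(\tau,\eta)$ of $\tau I_k(d)$, up to a fixed factor, where
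\[
I_k(d)=\int_0^dw_k(r)\sqrt{(d-r)(2-d+kr)}\,dr .
\]
Take $w_1=1$, and expand $I_1(d)/\sqrt{2-d}=\sum_ja_jd^{j+3/2}$. With $\mathrm B$ the beta function, $w_0=\sum_ja_jr^j/\mathrm B(j+1,3/2)$ is analytic near $0$, $w_0(0)=1$, and $I_0=I_1$. So the two scattering relations agree near this direction. In the other direction, $\eta=-\tau$, we have $\kappa=0$ for $k=0$ and $\kappa\ne0$ for $k=1$. Thus the two jets are not equivalent.

\end{document}
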